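\documentclass[letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\ddt}{\frac{d}{dt}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[1]{\langle#1\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Navier--Stokes equations with viscosity in one direction]{Global regularity of the three-dimensional Navier--Stokes equations with viscosity in one direction under steady helical stirring}
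\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the incompressible Navier--Stokes equations on a three-dimensional torus, with viscosity in the vertical direction only and with the steady force $A(\sin z,\cos z,0)$. Suppose that the vertical period is longer than the horizontal ones. For every $A>0$, we prove that all mean-free data in a ball of $H^5$ generate global solutions, which converge exponentially to a planar helical flow. The radius of the ball is at least $cA^{1/30}$ for large $A$. Thus every smooth mean-free datum has a global smooth solution once the force is strong enough. The condition on the periods is necessary for the stability of the helical flow.
\end{abstract}

\maketitle

\section{Introduction}

Let $\T^3=[0,L_1]\times[0,L_2]\times[0,2\pi]$ be a periodic box with horizontal variable $x=(x_1,x_2)$ and vertical variable $z$. We study the Navier--Stokes equations with viscosity in one direction:
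\begin{equation}\label{e:NS}
\pa_tU+U\cdot\nabla U+\nabla P=\pa_z^2U+Ah,\qquad \nabla\cdot U=0,\qquad U(0)=U_0 .
\end{equation}
Here $A\ge0$ is the strength of the stirring, and
\[
h(z)=(\sin z,\cos z,0)
\]
is the planar helical flow. The viscosity and the vertical period have been normalized by scaling. For each $A$, the field $Ah$ is a steady solution.

When the viscosity acts in two directions, small data give global solutions~\cite{CDGG,Paicu}. With only one viscous direction much less is known. The term $\pa_z^2U$ does not compensate the horizontal derivative in the nonlinearity, and it vanishes on all fields independent of $z$. In particular, for $A=0$ the system~\eqref{e:NS} contains the two-dimensional Euler equations. Global regularity with one-directional viscosity is a well-known problem even for small data; see~\cite{LinWuZhu} for its formulation on $\R^3$.

Paicu and Zhang~\cite{PaicuZhang} solved the small data problem between two no-slip plates, where the Poincar\'e inequality damps every mode. Without walls, the three-dimensional results that we know of use a background magnetic field together with magnetic diffusion~\cite{LinWuZhu,LWZZ}. In two dimensions, stability with vertical dissipation has been proved near the Couette flow~\cite{DengWuZhang}, and near rest for symmetric data~\cite{PaicuZhu}. The linear theory of the two-dimensional Kolmogorov flow with streamwise viscosity was worked out in~\cite{YangWuZhai}.

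It is also known that a strong flow can speed up dissipation~\cite{CKRZ} and suppress blow-up~\cite{KiselevXu}. Feng, Shi and Wang~\cite{FSW} showed that planar helical flows enhance the dissipation of a scalar on every nonzero horizontal mode, so that only a one-dimensional average is left. For the Navier--Stokes equations with full viscosity $\nu\Delta$, Shi and Wang~\cite{ShiWang} proved that $h$ is stable under perturbations of size $\nu^{7/4}$ when the vertical period is the longest. The same exponent was obtained for the three-dimensional Kolmogorov flow in~\cite{LiWeiZhang}. These nonlinear results use the horizontal part of the Laplacian.

We show that helical stirring of any strength can replace the horizontal viscosity, and that strong stirring gives global regularity for large data. We write $\bar f(z)$ for the horizontal average of $f$, and $f_{\neq}=f-\bar f$.

\begin{theorem}\label{t:main}
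Let $L_1,L_2<2\pi$ and $0<A_0\le1$. There are constants $c_0,c,C>0$, depending only on $L_1,L_2,A_0$, for which the following holds. Let $A\ge A_0$ and $\sigma\in[0,1]$. Let $U_0\in H^5(\T^3)$ be divergence free with zero mean, and suppose that
\begin{equation}\label{e:data}
\eps:=\norm{U_0-\sigma Ah}_{H^5}\le c_0A^{1/30}.
\end{equation}
Then~\eqref{e:NS} has a unique global solution $U\in C([0,\infty);H^5)$. With $a(t)=A-(1-\sigma)Ae^{-t}$, it satisfies
\begin{equation}\label{e:decay}
\norm{U(t)-a(t)h}_{L^2}\le C\eps e^{-ct},\qquad \norm{U_{\neq}(t)}_{L^2}\le C\eps e^{-cA^{2/7}t}.
\end{equation}
If $U_0$ is smooth, then $U$ is smooth, and $U(t)\to Ah$ exponentially in every $H^s$.
\end{theorem}

The choice $\sigma=0$ gives a result for data that do not depend on $A$.

\begin{corollary}\label{c:large}
Let $L_1,L_2<2\pi$. There is $C=C(L_1,L_2)$ such that, for every smooth divergence-free $U_0$ with zero mean, the solution of~\eqref{e:NS} is global and smooth whenever $A\ge 1+C\norm{U_0}_{H^5}^{30}$.
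\end{corollary}

Some comments are in order.

\begin{remark}\hfill
\begin{itemize}
\item[(1)] Since $A_0$ is arbitrary, an arbitrarily weak steady force gives small data global regularity. To our knowledge, no open set of global solutions of~\eqref{e:NS} was known before, for any $A$. The constant $c_0$ depends on $A_0$, and we make no claim about the case $A=0$ or about the whole space.
\item[(2)] Take $\sigma=1$ and $\nu=A^{-1}$, and rescale the steady flow to unit amplitude. The theorem then allows mean-free perturbations of size $\nu^{29/30}$, with viscosity $\nu\pa_z^2$. This exponent is below $1$, which is what makes large data admissible. We have not optimized the exponents in~\eqref{e:data} and~\eqref{e:decay}.
\end{itemize}
\end{remark}

The next theorem shows that the stability of $Ah$ fails on all other boxes.

\begin{theorem}\label{t:sharp}
Let $A>0$. If $\max(L_1,L_2)=2\pi$, then $Ah$ is a limit in $C^\infty$ of other mean-free steady solutions of~\eqref{e:NS}. If $\max(L_1,L_2)>2\pi$, then the linearization of~\eqref{e:NS} at $Ah$ has an eigenvalue with positive real part.
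\end{theorem}

Combining semigroup bounds with Duhamel's formula would lose a horizontal derivative in~\eqref{e:NS}. We therefore build the effect of the flow into an energy functional. We add to the natural energy a corrector of order $-1$ in $x$, in the manner of the compensating functions of Shizuta and Kawashima~\cite{SK}. The transport term can then be integrated by parts against the corrector without loss. The corrector comes from an explicit positive commutator, in the sense of~\cite{Kato}, for the tridiagonal system of Meshalkin and Sinai~\cite{MS}. It gives both enhanced dissipation and a time-integrated form of inviscid damping, and the latter is needed for large data. For the Kolmogorov flow these two effects were obtained by other methods in~\cite{WZ,WZZ}.

We also use three known devices. The reduction of $h\cdot\nabla$ to a shifted sine on each horizontal mode is from~\cite{FSW}. The weight $1+\Delta^{-1}$ is classical for the Kolmogorov flow; see~\cite{LiWeiZhang}. The unknowns $\Delta U_3$ and $(\nabla\times U)_3$, and the use of the symmetry of $h$ to handle their coupling, appear in~\cite{ShiWang}.

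In Sections~\ref{s:linear} and~\ref{s:global}, the constants $C,c$ and those implicit in $\lesssim$ and $\simeq$ depend only on $L_1,L_2,A_0$, unless stated otherwise. Integrals over $\T^3$ are normalized to total mass one. We set
\[
\ip{f,g}_s=\sum_{|\alpha|\le s}\ip{\pa_x^\alpha f,\pa_x^\alpha g}_{L^2},\qquad
\norm f_s=\ip{f,f}_s^{1/2},\qquad |f|_s=\sup_z\norm{f(\cdot,z)}_{H^s_x}.
\]
These norms count horizontal derivatives only.

Section~\ref{s:linear} constructs the energy functional for the linearized system. Section~\ref{s:global} proves Theorem~\ref{t:main} by a bootstrap argument, and Section~\ref{s:sharp} proves Theorem~\ref{t:sharp}.

\section{Dissipation enhancement for the linearized system}\label{s:linear}

Let $a(t)$ be as in Theorem~\ref{t:main}. It is nondecreasing, and
\begin{equation}\label{e:a}
a'+a=A,\qquad \tfrac12A\min(t,1)\le a(t)\le A .
\end{equation}
We consider the system
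\begin{equation}\label{e:lin}
\begin{aligned}
\pa_t\zeta+a\,h\cdot\nabla(\zeta+\Delta^{-1}\zeta)-\pa_z^2\zeta&=G_1,\\
\pa_tq+a\,h\cdot\nabla q-\pa_z^2q&=G_2,
\end{aligned}
\end{equation}
for smooth functions $\zeta,q$ with zero horizontal average. It will be derived from~\eqref{e:NS} in Section~\ref{s:global}.

Every nonzero horizontal wave vector $k\in\frac{2\pi}{L_1}\Z\times\frac{2\pi}{L_2}\Z$ satisfies $|k|\ge\kappa:=2\pi/\max(L_1,L_2)>1$. Write $k=|k|(\cos\theta_k,\sin\theta_k)$, so that $k_1h_1+k_2h_2=|k|\sin(z+\theta_k)$. If we expand
\[
g=\sum_{k\ne0}\sum_{n\in\Z}g_{k,n}\,e^{ik\cdot x+in(z+\theta_k)},
\]
then
\begin{equation}\label{e:shift}
(h\cdot\nabla g)_{k,n}=\tfrac12|k|\,(g_{k,n-1}-g_{k,n+1}).
\end{equation}
We introduce two nondecreasing functions of time,
\[
R=(a+A^{5/7}+32)^{1/5},\qquad \mu=a+R^2 .
\]
They satisfy $R\ge\max(2,A^{1/7})$ and $\mu\le2R^5$. The solution is measured by
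\begin{gather*}
X^2=\norm\zeta_3^2+\norm q_3^2,\qquad S^2=X^2+\norm{\pa_z\zeta}_3^2+\norm{\pa_zq}_3^2,\\
\cI=\sum_{k\ne0}\sum_n\frac{|k|^6|\zeta_{k,n}|^2}{(|k|^2+n^2)^{3/2}},\qquad
\cD=S^2+R^2X^2+\mu\,\cI .
\end{gather*}
In $\cD$, the term $R^2X^2$ records enhanced dissipation and $\mu\cI$ records inviscid damping.

\begin{proposition}\label{p:lin}
There are self-adjoint operators $B_1(t),B_2(t)$ on functions with zero horizontal average, commuting with $\pa_{x_1}$ and $\pa_{x_2}$, with the following properties.
\begin{itemize}
\item[(i)] We have $\norm{B_jg}_3+\norm{\nabla_xB_jg}_3\lesssim\norm g_3$ and $\norm{\pa_zB_jg}_3\lesssim\norm g_3+\norm{\pa_zg}_3$.
\item[(ii)] The functional $\Phi=\ip{(1+B_1)\zeta,\zeta}_3+\ip{(1+B_2)q,q}_3$ satisfies $\Phi\simeq X^2$.
\item[(iii)] There are a constant $c_*>0$ and a function $\rho\ge0$ with $\int_0^\infty\rho\,dt\lesssim1$ such that every solution of~\eqref{e:lin} satisfies
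\begin{equation}\label{e:Phi}
\ddt\Phi+c_*\cD\le C\rho\,\Phi+\cN,
\end{equation}
where $\cN=2\Re\ip{G_1,(1+B_1)\zeta}_3+2\Re\ip{G_2,(1+B_2)q}_3$.
\end{itemize}
\end{proposition}

Since $\cD\gtrsim R^2\Phi$, Gr\"onwall's inequality gives the following consequence, which we record first.

\begin{corollary}\label{c:lin}
Suppose that $\cN\le\frac12c_*\cD$ on $[0,T]$, as is the case when $G_1=G_2=0$. Then for $t\le T$,
\[
X(t)\lesssim X(0)\exp\Big(-c\int_0^tR^2\,d\tau\Big),\qquad \int_0^t\cD\,d\tau\lesssim X(0)^2 .
\]
\end{corollary}

The proposition rests on a commutator estimate in $\ell^2(\Z)$. Fix $k\neq0$, and take either
\begin{equation}\label{e:beta}
\beta_n=1-\frac1{|k|^2+n^2}\qquad\text{or}\qquad\beta_n=1 .
\end{equation}
In both cases $\beta_*\le\beta_n\le1$, where $\beta_*=1-\kappa^{-2}>0$. Put $\gamma_n=\frac12\sqrt{\beta_n\beta_{n+1}}$. For $r\ge1$, define
\[
d_n=\frac r{r^2+n^2},\qquad m_0=\frac{d_0}2,\qquad m_n-m_{n-1}=d_n\quad(n\in\Z).
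\]
We use the operators $(Nf)_n=nf_n$ and
\[
(Jf)_n=\gamma_{n-1}f_{n-1}-\gamma_nf_{n+1},\qquad
(M_rf)_n=\tfrac12\big(m_{n-1}\gamma_{n-1}f_{n-1}+m_n\gamma_nf_{n+1}\big).
\]
The operator $J$ is skew-adjoint and $M_r$ is self-adjoint.

\begin{lemma}\label{l:comm}
For both choices in~\eqref{e:beta} and all $r\ge1$, we have
\begin{gather}
\norm{M_r}+r\norm{\pa_rM_r}\lesssim1,\qquad\norm{NM_rf}\lesssim\norm{Nf}+\norm f,\label{e:Mbd}\\
2\Re\ip{M_rf,Jf}\ge cr^{-3}\norm f^2-Cr^{-5}\norm{Nf}^2.\label{e:M1}
\end{gather}
For the first choice and $r=|k|$, we also have
\begin{equation}\label{e:M2}
2\Re\ip{M_{|k|}f,Jf}\ge c\sum_n(|k|^2+n^2)^{-3/2}|f_n|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The bounds~\eqref{e:Mbd} follow from $\sum_nd_n\le1+\pi$ and $r|\pa_rd_n|\le d_n$. Multiplying out and shifting indices, we find
\[
2\Re\ip{M_rf,Jf}=\sum_n(m_n\gamma_n^2-m_{n-1}\gamma_{n-1}^2)|f_n|^2+\sum_nd_n\gamma_{n-1}\gamma_n\Re(f_{n-1}\overline{f_{n+1}}).
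\]
Since $2\gamma_{n-1}\gamma_n|f_{n-1}f_{n+1}|\le\gamma_{n-1}^2|f_{n-1}|^2+\gamma_n^2|f_{n+1}|^2$, this is at least $\sum_nV_n|f_n|^2$, where
\begin{align}
V_n&=\gamma_n^2\big(m_n-\tfrac12d_{n+1}\big)-\gamma_{n-1}^2\big(m_{n-1}+\tfrac12d_{n-1}\big)\notag\\
&=\frac{\gamma_n^2+\gamma_{n-1}^2}4\,(2d_n-d_{n+1}-d_{n-1})+(\gamma_n^2-\gamma_{n-1}^2)\,\tilde m_n\label{e:V}
\end{align}
and
\[
\tilde m_n=\frac{m_n+m_{n-1}}2+\frac{d_{n-1}-d_{n+1}}4 .
\]
The sequence $\tilde m_n$ is odd and $V_n$ is even, so we may assume $n\ge0$. For $n\ge1$, the monotonicity of $d_n$ gives
\begin{equation}\label{e:mt}
\tilde m_n\ge\tfrac12d_0+d_1+\dots+d_{n-1}+\tfrac12d_n\ge\max\Big(nd_n,\ \tfrac12\arctan\frac nr\Big).
\end{equation}
Moreover $\gamma_n\ge\gamma_{n-1}$ for $n\geq 1$. Hence the last term in~\eqref{e:V} is nonnegative. A direct computation shows that
\begin{equation}\label{e:d2}
2d_n-d_{n+1}-d_{n-1}=\frac{2d_n(r^2+1-3n^2)}{\Pi_n},\qquad\Pi_n=\big(r^2+(n+1)^2\big)\big(r^2+(n-1)^2\big).
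\end{equation}
This quantity is at least $cr^{-3}$ for $n\le r/2$. For every $n$ its absolute value is at most $Cr^{-3}$, because it is a second difference of the function $s\mapsto r/(r^2+s^2)$. Therefore $V_n\ge cr^{-3}-Cn^2r^{-5}$, which proves~\eqref{e:M1}.

Now take the first choice in~\eqref{e:beta} and $r=|k|$. Then
\[
\gamma_n^2-\gamma_{n-1}^2=\tfrac14\beta_n(\beta_{n+1}-\beta_{n-1})=\frac{n\beta_n}{\Pi_n},
\]
with the same denominator as in~\eqref{e:d2}. Using $2\beta_*\le\beta_{n+1}+\beta_{n-1}\le2$ and $n\tilde m_n\ge n^2d_n$, we obtain
\[
V_n=\frac{\beta_n}{\Pi_n}\Big(\frac{\beta_{n+1}+\beta_{n-1}}8\,d_n(r^2+1-3n^2)+n\tilde m_n\Big)
\ge\frac{\beta_*}{4\Pi_n}\big(\beta_*r^2d_n+n\tilde m_n\big).
\]
If $n\le r$, then $r^2d_n\ge r/2$. If $n\ge r$, then $n\tilde m_n\ge\pi n/8$ by~\eqref{e:mt}. Since $\Pi_n\lesssim(r^2+n^2)^2$, the estimate~\eqref{e:M2} follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:lin}]
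We first define $\rho$. Let $a_*=\min(A^{5/7},A/2)$, let $t_*$ be the first time at which $a\ge a_*$, and set
\[
\rho=R^2\,\mathbf 1_{\{t<t_*\}}+(R')^2R^{-4}.
\]
For $t<t_*$ we have $a'\ge A/2$ and $R^2\lesssim A^{2/7}$. Hence $t_*\le2A^{-2/7}$, and the first term has integral $\lesssim1$. Since $0\le R'\le AR^{-4}$, the second term has integral at most
\[
A\int_0^\infty R'R^{-8}\,dt\le AR(0)^{-7}\le1 .
\]
For $t\ge t_*$ we have $a\gtrsim R^5$. It follows that, for all $t$,
\begin{equation}\label{e:rate}
aR^{-3}\ge c_1R^2-\rho
\end{equation}
with a constant $c_1\in(0,1]$.

Fix $k\ne0$, take the first choice in~\eqref{e:beta}, and put $f_n=\beta_n^{1/2}\zeta_{k,n}$. Suppose for the moment that $G_1=0$. By~\eqref{e:shift}, the first equation of~\eqref{e:lin} becomes
\[
\pa_tf=-a|k|Jf-N^2f .
\]
For a small constant $\delta>0$, define
\[
\phi_k=\norm f^2+\frac\delta{|k|}\ip{(M_R+M_{|k|})f,f}.
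\]
By~\eqref{e:Mbd}, $\phi_k\simeq\norm f^2$ if $\delta$ is small. We differentiate in time and apply Lemma~\ref{l:comm}. Using $aR^{-5}\le1$ and $|\ip{M_rf,N^2f}|\le\norm{NM_rf}\norm{Nf}$, we get
\[
\ddt\phi_k+2\norm{Nf}^2+c_2\delta a\Big(R^{-3}\norm f^2+\sum_n\frac{|f_n|^2}{(|k|^2+n^2)^{3/2}}\Big)
\le C\delta\Big(\norm{Nf}^2+\norm{Nf}\norm f+\frac{R'}R\norm f^2\Big)
\]
for some $c_2>0$. By Young's inequality, the right side is at most
\[
\tfrac12c_1c_2\delta R^2\norm f^2+C'\delta\norm{Nf}^2+C'\delta\rho\norm f^2,
\]
with $C'$ independent of $\delta$. We fix $\delta\le1/C'$. Then~\eqref{e:rate} yields
\begin{equation}\label{e:phik}
\ddt\phi_k+c\Big(\norm{Nf}^2+R^2\norm f^2+a\sum_n\frac{|f_n|^2}{(|k|^2+n^2)^{3/2}}\Big)\le C\rho\,\phi_k .
\end{equation}
For $q$ we take $\beta_n=1$ and $f_n=q_{k,n}$, and we omit $M_{|k|}$. The same computation gives~\eqref{e:phik} without the sum.

Accordingly, we define the operators on the $k$th horizontal mode by
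\[
B_1=\beta-1+\frac\delta{|k|}\,\beta^{1/2}(M_R+M_{|k|})\beta^{1/2},\qquad B_2=\frac\delta{|k|}M_R .
\]
Here $\beta$ denotes multiplication by $\beta_n$, and the first choice in~\eqref{e:beta} is used for $B_1$ and the second for $B_2$. Property (i) follows from~\eqref{e:Mbd} and $|k|(1-\beta_n)\le1$. The functional $\Phi$ is the sum of all the $\phi_k$ with the weights $\sum_{|\alpha|\le3}k^{2\alpha}\simeq|k|^6$, which gives (ii). Summing~\eqref{e:phik} and using $\cI\lesssim X^2$, we obtain (iii) for $G_1=G_2=0$. In general the sources contribute exactly $\cN$ to $\ddt\Phi$.
\end{proof}

\begin{example}
The rotation of $h$ with height cannot be dispensed with. If $h$ is replaced by the Kolmogorov flow $(\sin z,0,0)$, the factor $|k|$ in~\eqref{e:shift} is replaced by $k_1$, which may vanish. In that case $(A\sin z+g(x_2),0,0)$ is a steady solution for every periodic $g$, and no decay estimate like~\eqref{e:decay} can hold.
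\end{example}

\section{Global existence of the 3D Navier--Stokes equations with vertical viscosity}\label{s:global}

The viscous term has a favorable sign in every Sobolev energy estimate. The local theory of the Euler equations~\cite[Chapter~3]{MB} therefore applies to~\eqref{e:NS}. For $m\ge3$, divergence-free data in $H^m$ have a unique solution in $C([0,T_{\max});H^m)$. If $T_{\max}<\infty$, then $\int_0^{T_{\max}}\norm{\nabla U}_{L^\infty}dt=\infty$. We assume that $U_0$ is smooth and $\eps>0$, and treat data in $H^5$ by approximation.

Write $U=a(t)h+u$ and $u=(v,w)$, where $v=(v_1,v_2)$. By~\eqref{e:a},
\begin{equation}\label{e:u}
\pa_tu+a\,(h\cdot\nabla u+wh')+u\cdot\nabla u+\nabla p=\pa_z^2u,\qquad\nabla\cdot u=0 .
\end{equation}
The mean of $u$ remains zero. Since $\pa_z\bar w=0$, we have $\bar w=0$, and the horizontal average solves
\begin{equation}\label{e:vbar}
\pa_t\bar v-\pa_z^2\bar v=-\pa_z\overline{wv_{\neq}} .
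\end{equation}
The remaining part of $u$ is described by
\[
\zeta=\Delta w,\qquad\eta=\pa_1v_2-\pa_2v_1,\qquad q=\zeta+\eta,
\]
where $\pa_i=\pa_{x_i}$. We apply to~\eqref{e:u} the operators $G\mapsto\Delta_xG_3-\pa_z(\pa_1G_1+\pa_2G_2)$ and $G\mapsto\pa_1G_2-\pa_2G_1$, both of which annihilate gradients. Using $h''=-h$ and $h'=(h_2,-h_1,0)$, we obtain
\begin{align}
\pa_t\zeta+a\,h\cdot\nabla(\zeta+w)-\pa_z^2\zeta&=-u\cdot\nabla\zeta+\pa_zF_1-F_2-F_3-F_4,\label{e:zeta}\\
\pa_t\eta+a\,h\cdot\nabla(\eta-w)-\pa_z^2\eta&=-u\cdot\nabla\eta+F_0.\label{e:eta}
\end{align}
With summation over $i,j\in\{1,2\}$, the nonlinear terms are
\begin{gather*}
F_0=\eta\,\pa_zw+\pa_zv_1\,\pa_2w-\pa_zv_2\,\pa_1w,\qquad F_1=\pa_iv_j\,\pa_jv_i+\pa_zv\cdot\nabla_xw,\\
F_2=2\,\pa_iu\cdot\nabla\pa_iw+\zeta\,\pa_zw,\qquad F_3=\pa_zv\cdot\nabla_x\pa_zw,\qquad F_4=\Delta_xv\cdot\nabla_xw .
\end{gather*}
The terms $h\cdot\nabla w$ cancel when~\eqref{e:zeta} and~\eqref{e:eta} are added. Thus $(\zeta,q)$ solves~\eqref{e:lin} with
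\[
G_1=-u\cdot\nabla\zeta+\pa_zF_1-F_2-F_3-F_4,\qquad G_2=-u\cdot\nabla q+\pa_zF_1+F_0-F_2-F_3-F_4 .
\]

Besides $X,S,\cI,\cD$, we use the quantities
\begin{gather*}
X_\infty=(XS)^{1/2},\qquad V=\norm{\pa_z\bar v}_{L^2},\qquad Y=\norm\eta_4,\\
Z=\norm{\pa_zu}_3,\qquad Z_1=\norm{\pa_z^2u}_3,\qquad W=|\nabla_xw|_3,\qquad W_0=\norm{\nabla_xw}_{L^\infty}.
\end{gather*}
Note that $X\le X_\infty\le S$ and that $X+V+Y+Z\lesssim\eps$ at $t=0$. We recall that, for $s\ge2$,
\begin{equation}\label{e:prod}
\norm{fg}_s\lesssim|f|_s\norm g_s,\qquad|f|_s^2\lesssim\norm f_s\big(\norm f_s+\norm{\pa_zf}_s\big).
\end{equation}
The field $v_{\neq}$ has horizontal curl $\eta$ and horizontal divergence $-\pa_zw$. Plancherel's theorem, \eqref{e:prod} and the Poincar\'e inequality in $z$ then give
\begin{equation}\label{e:ell}
\begin{gathered}
\norm{u_{\neq}}_4+\norm{\nabla^2w}_3+|w|_3+|\nabla w|_3\lesssim X,\qquad|u_{\neq}|_4+|\nabla^2w|_3\lesssim X_\infty,\\
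|v|_3+\norm{\pa_zu}_4\lesssim S+V,\qquad\norm{\Delta_xv}_3\lesssim Y+X,\qquad Z+|\pa_zu|_3\lesssim Z_1 .
\end{gathered}
\end{equation}
Let $s\in\{3,4\}$ and $|\alpha|\le s$. At each fixed $z$, the Leibniz rule and the standard product estimates on $\T^2$ give
\[
\norm{[\pa_x^\alpha,u\cdot\nabla]g}_{L^2_x}\lesssim\norm{\nabla_xv}_{H^3_x}\norm g_{H^s_x}+\norm{\nabla_xw}_{H^3_x}\norm{\pa_zg}_{H^s_x}.
\]
We take the $L^2_z$ norm, with the supremum in $z$ placed on $g$ in the first product and on $\nabla_xw$ in the second. Since $\nabla\cdot u=0$, it follows that for real $g$,
\begin{equation}\label{e:transport}
|\ip{u\cdot\nabla g,g}_s|\lesssim X\big(\norm g_s+\norm{\pa_zg}_s\big)\norm g_s .
\end{equation}

\begin{lemma}\label{l:N}
The term $\cN$ in~\eqref{e:Phi} satisfies
\begin{equation}\label{e:N}
|\cN|\lesssim(X+V)SX_\infty+SZW+XYW_0 .
\end{equation}
Moreover, for every $K>0$,
\begin{equation}\label{e:W}
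W\lesssim K\cI^{1/2}+K^{-1/2}X,\qquad W_0\lesssim(\log R)^{1/2}\cI^{1/2}+R^{-3/2}X .
\end{equation}
\end{lemma}

\begin{proof}
Let $(g,B)$ be $(\zeta,B_1)$ or $(q,B_2)$. By~\eqref{e:transport}, $|\ip{u\cdot\nabla g,g}_3|\lesssim X^2S$. For the corrector we write $u\cdot\nabla g=\nabla\cdot(ug)$ and integrate by parts. Proposition~\ref{p:lin}(i) gives
\[
|\ip{u\cdot\nabla g,Bg}_3|\le\norm{vg}_3\norm{\nabla_xBg}_3+\norm{wg}_3\norm{\pa_zBg}_3\lesssim(S+V)X^2 .
\]

Next, $\norm{(1+B)g}_3\lesssim X$ and $\norm{\pa_z(1+B)g}_3\lesssim S$. After one integration by parts in $z$, the terms $F_0,\pa_zF_1,F_2$ therefore contribute at most a constant times
\[
S\big(\norm{F_0}_3+\norm{F_1}_3+\norm{F_2}_3\big)\lesssim S(XX_\infty+ZW),
\]
where we used~\eqref{e:prod} and~\eqref{e:ell}. The term $F_3$ contributes
\[
X\norm{F_3}_3\lesssim XZ|\nabla^2w|_3\lesssim X(S+V)X_\infty .
\]
For $F_4$ we use the tame estimate $\norm{f_1f_2}_{H^3_x}\lesssim\norm{f_1}_{H^3_x}\norm{f_2}_{L^\infty_x}+\norm{f_1}_{H^2_x}\norm{f_2}_{H^3_x}$. Since $W_0\lesssim W\lesssim X$, it gives
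\[
X\norm{F_4}_3\lesssim X\big(\norm{\Delta_xv}_3W_0+\norm{\Delta_xv}_2W\big)\lesssim XYW_0+X^3 .
\]
As $X\le X_\infty\le S$, these bounds add up to~\eqref{e:N}.

To prove~\eqref{e:W}, we start from
\[
W^2\lesssim\sum_{k\ne0}|k|^6\Big(\sum_n\frac{|k||\zeta_{k,n}|}{|k|^2+n^2}\Big)^2,\qquad
W_0\le\sum_{k\ne0}\sum_n\frac{|k||\zeta_{k,n}|}{|k|^2+n^2},
\]
and apply the Cauchy--Schwarz inequality. In the first sum, the modes with $|k|\le K$ and $|n|\le K$ contribute $\lesssim K^2\cI$, because $\sum_{|n|\le K}|k|^2(|k|^2+n^2)^{-1/2}\le3K^2$ for such $k$. The other modes contribute $\lesssim K^{-1}X^2$, because for each $k$ the sum of $(|k|^2+n^2)^{-1}$ over the remaining $n$ is $\lesssim K^{-1}$. In the second sum we separate $|n|\le R$ from $|n|>R$ and use
\[
\sum_{k\ne0}|k|^{-4}\sum_{|n|\le R}(|k|^2+n^2)^{-1/2}\lesssim\log R,\qquad
\sum_{k\ne0}|k|^{-4}\sum_{|n|>R}n^{-4}\lesssim R^{-3}.\qedhere
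\]
\end{proof}

We now set up the bootstrap. For a large constant $C_*$, the \emph{bootstrap assumptions} are
\begin{itemize}
\item[(H1)] $X+V\le2C_*\eps$,
\item[(H2)] $Z\le2C_*\eps A^{-1/10}\mu^{1/2}$,
\item[(H3)] $Y\le2C_*\eps\mu R^{-2}$.
\end{itemize}
Since $\mu\ge R^2\ge A^{2/7}$ and $A\ge A_0$, they hold for a short time if $C_*$ is large. Let $[0,t_0)$, with $t_0\le T_{\max}$, be the maximal interval on which they hold. We will prove on $[0,t_0)$ the \emph{bootstrap estimates}
\begin{itemize}
\item[(B1)] $X+V\le C_*\eps$,
\item[(B2)] $Z\le C_*\eps A^{-1/10}\mu^{1/2}$,
\item[(B3)] $Y\le C_*\eps\mu R^{-2}$.
\end{itemize}
Lemmas~\ref{l:B1}--\ref{l:B3} below give these three bounds with constants that do not depend on $C_*$, provided that $c_0\le1$ is small in terms of $C_*$. We may thus fix $C_*$ first and $c_0$ afterwards. The first lemma contains the main estimate.

\begin{lemma}\label{l:B1}
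Assume \emph{(H1)--(H3)}. If $c_0$ is sufficiently small, then for $t<t_0$,
\begin{equation}\label{e:B1}
X(t)\lesssim\eps\exp\Big(-c\int_0^tR^2d\tau\Big),\qquad V(t)\lesssim\eps e^{-ct},\qquad\int_0^{t}(\cD+V^2)\,d\tau\lesssim\eps^2 .
\end{equation}
\end{lemma}

\begin{proof}
In this proof, $\lesssim_*$ allows the constant to depend on $C_*$ as well. By the definition of $\cD$,
\begin{equation}\label{e:Dbd}
S\le\cD^{1/2},\qquad X\le R^{-1}\cD^{1/2},\qquad X_\infty\le A^{-1/14}\cD^{1/2},\qquad\cI\le\mu^{-1}\cD .
\end{equation}
We estimate the three terms in~\eqref{e:N}. By (H1), the first is $\lesssim_*\eps A^{-1/14}\cD$.

For the second, note that $ZX\lesssim(S+V)X\lesssim_*\eps S$. We apply~\eqref{e:W} with $K=A^{1/15}$ and use (H2):
\begin{equation}\label{e:ZW}
ZW\lesssim KZ\cI^{1/2}+K^{-1/2}ZX\lesssim_*\eps\big(KA^{-1/10}+K^{-1/2}\big)\cD^{1/2}=2\eps A^{-1/30}\cD^{1/2}.
\end{equation}

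For the third, \eqref{e:W} and $\mu\le2R^5$ give $W_0\lesssim(\log R)^{1/2}\mu^{-1/2}\cD^{1/2}$. Hence, by (H3),
\[
XYW_0\lesssim_*\eps\,\mu^{1/2}R^{-3}(\log R)^{1/2}\cD\lesssim\eps R^{-1/4}\cD\le\eps A^{-1/28}\cD .
\]

Altogether, $|\cN|\lesssim_*\eps A^{-1/30}\cD\le c_0\cD$. For small $c_0$ we have $\cN\le\frac12c_*\cD$, and Corollary~\ref{c:lin} gives the bound for $X$.

It remains to treat the horizontal average. We test~\eqref{e:vbar} with $-\pa_z^2\bar v$ and use $V\le\norm{\pa_z^2\bar v}_{L^2}$. By~\eqref{e:Dbd} and~\eqref{e:ZW},
\[
\ddt V^2+V^2\le\norm{\pa_z(wv_{\neq})}_{L^2}^2\lesssim(X^2+ZW)^2\lesssim_*c_0^2\,\cD .
\]
Adding this to~\eqref{e:Phi} and decreasing $c_0$, we arrive at
\[
\ddt(\Phi+V^2)+\tfrac14c_*\cD+V^2\le C\rho\,(\Phi+V^2).
\]
Since $\cD\gtrsim\Phi$ and $\int_0^\infty\rho\,dt\lesssim1$, the other two bounds in~\eqref{e:B1} follow.
\end{proof}

Since $R^2\ge A^{2/7}$ and $\eps\le A^{1/30}$, the lemma implies that on $[0,t_0)$,
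\begin{equation}\label{e:Xint}
\norm u_3\lesssim\eps,\qquad\int_0^{t_0}R^2X\,dt\lesssim\eps,\qquad\int_0^{t_0}(X+X^2)\,dt\lesssim(\eps+\eps^2)A^{-2/7}\lesssim1 .
\end{equation}
We defer Lemmas~\ref{l:B2} and~\ref{l:B3} and first explain how the theorem follows from them.

\begin{proof}[Proof of Theorem~\ref{t:main}]
By (B1)--(B3) and continuity, $t_0=T_{\max}$. From~\eqref{e:ell} we have $\norm{\nabla u}_{L^\infty}\lesssim S+Z_1$. Lemmas~\ref{l:B1} and~\ref{l:B2} then give
\begin{equation}\label{e:Lip}
\int_0^{T_{\max}}\norm{\nabla u}_{L^\infty}^2\,dt\le C_A,
\end{equation}
where $C_A$ depends also on $A$. Hence $T_{\max}=\infty$. The estimates~\eqref{e:decay} follow from~\eqref{e:B1}, because $\norm{u_{\neq}}_{L^2}\lesssim X$ and $\norm{\bar v}_{L^2}\le V$.

For the higher norms, let $E_m=\norm u_m^2+\norm{\pa_z^mu}_{L^2}^2$, which is equivalent to $\norm u_{H^m}^2$. The derivatives $\pa_x^\alpha$ commute with $h$, and $|h'|=1$. Thus~\eqref{e:u} and the usual commutator estimate give
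\[
\frac12\ddt E_m+\norm{\pa_z^{m+1}u}_{L^2}^2\le AE_m+C_mAE_m^{1/2}\norm{\pa_z^mu}_{L^2}+C_m\norm{\nabla u}_{L^\infty}E_m .
\]
By interpolation in $z$, the middle term is at most $E_m+\norm{\pa_z^{m+1}u}_{L^2}^2+C_{m,A}\norm u_{L^2}^2$. Using~\eqref{e:Lip} and Gr\"onwall's inequality, we get
\begin{equation}\label{e:Hm}
\norm{u(t)}_{H^m}\le C\big(m,A,\norm{u(0)}_{H^m}\big)\,e^{(A+2)t}.
\end{equation}
The growth rate does not depend on $m$. Given $s$, we interpolate between~\eqref{e:decay} and~\eqref{e:Hm} with $m$ large, and find that $\norm{u(t)}_{H^s}$ decays exponentially. Since $|a(t)-A|\le Ae^{-t}$, so does $\norm{U(t)-Ah}_{H^s}$.

Finally, suppose only that $U_0\in H^5$. The Fourier truncations of $u(0)$ are smooth and have $H^5$ norm at most $\eps$. By~\eqref{e:Hm}, the corresponding solutions are uniformly bounded in $H^5$ on bounded time intervals. The $L^2$ energy estimate for differences shows that they converge in $L^2$ to the solution with datum $U_0$, as long as the latter exists. That solution is therefore bounded in $H^5$ on bounded intervals. Hence it is global, and it satisfies~\eqref{e:decay}.
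\end{proof}

We return to (B2) and (B3). In both lemmas, $c_0$ is as in Lemma~\ref{l:B1}.

\begin{lemma}\label{l:B2}
Assume \emph{(H1)--(H3)}. Then $Z\lesssim\eps A^{-1/10}\mu^{1/2}$ on $[0,t_0)$, and $\int_0^{t_0}Z_1^2\,dt\le C_A$.
\end{lemma}

\begin{proof}
Differentiating~\eqref{e:u} in $z$ gives
\[
\pa_t\pa_zu+(ah+u)\cdot\nabla\pa_zu+\nabla\pa_zp-\pa_z^3u=-a\big(h'\cdot\nabla u+\pa_z(wh')\big)-\pa_zv\cdot\nabla_xu-\pa_zw\,\pa_zu .
\]
By~\eqref{e:prod} and~\eqref{e:ell}, the norm $\norm\cdot_3$ of the right side is $\lesssim aX+XZ_1$. We pair the equation with $\pa_zu$ in $\ip{\cdot,\cdot}_3$. The pressure and the term $ah\cdot\nabla\pa_zu$ drop out. By~\eqref{e:transport}, the other transport term is $\lesssim XZ_1Z$. Young's inequality yields
\begin{equation}\label{e:Z}
\ddt Z^2+Z_1^2\le CaXZ+CX^2Z^2 .
\end{equation}

With the same constant $C$, put $\tilde Z=Z\exp(-\frac C2\int_0^tX^2d\tau)$. Then $\tilde Z\simeq Z$ by~\eqref{e:Xint}. Moreover, $Z^2\le\norm u_3Z_1\lesssim\eps Z_1$. Hence
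\[
\ddt\tilde Z^2\le C\eps a\tilde Z-c\eps^{-2}\tilde Z^4 .
\]
Recall that $a$ is nondecreasing. If we drop the last term, we get $\tilde Z(t)\lesssim\eps(1+ta(t))$. On the other hand, on $[0,t]$ the right side is negative whenever $\tilde Z$ exceeds a fixed multiple of $\eps a(t)^{1/3}$. Therefore
\[
Z^2\lesssim\eps^2\big(1+\min(t^2a^2,a^{2/3})\big).
\]
If $t\ge1$, then $a\ge A/2$, and so $a^{2/3}\lesssim A^{-1/5}a$. If $t\le1$, then $t\le2a/A$ by~\eqref{e:a}, and so
\[
\min(t^2a^2,a^{2/3})\lesssim(a^4A^{-2})^{1/10}(a^{2/3})^{9/10}=A^{-1/5}a .
\]
Finally, $1\le A^{-2/7}R^2\lesssim A^{-1/5}R^2$. This proves $Z^2\lesssim\eps^2A^{-1/5}\mu$. In particular $Z\le C_A$, and the bound for $Z_1$ follows by integrating~\eqref{e:Z} and using~\eqref{e:Xint}.
\end{proof}

\begin{lemma}\label{l:B3}
Assume \emph{(H1)--(H3)}. Then $Y\lesssim\eps\mu R^{-2}$ on $[0,t_0)$.
\end{lemma}

\begin{proof}
We pair~\eqref{e:eta} with $\eta$ in $\ip{\cdot,\cdot}_4$. Since $\bar w=0$, the bounds~\eqref{e:ell} give $\norm{\nabla w}_4\lesssim X$. Thus $\norm{h\cdot\nabla w}_4\lesssim X$, and
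\[
\norm{F_0}_4\lesssim|\eta|_4\norm{\pa_zw}_4+\norm{\pa_zv}_4|\nabla_xw|_4\lesssim X\big(Y+\norm{\pa_z\eta}_4\big)+(S+V)X_\infty .
\]
The transport term is estimated by~\eqref{e:transport} with $s=4$. Absorbing $\norm{\pa_z\eta}_4$ into the dissipation, we obtain
\[
\ddt Y^2\lesssim(X+X^2)Y^2+\big(aX+(S+V)X_\infty\big)Y .
\]
By~\eqref{e:Xint} and Gr\"onwall's inequality,
\[
Y(t)\lesssim\eps+\int_0^taX\,d\tau+\int_0^t(S+V)X_\infty\,d\tau .
\]
The function $aR^{-2}$ is nondecreasing, so the first integral is $\lesssim\eps\,a(t)R(t)^{-2}$ by~\eqref{e:Xint}. By~\eqref{e:Dbd} and~\eqref{e:B1}, the second is $\lesssim\eps^2A^{-1/14}\lesssim\eps$. Since $1+aR^{-2}=\mu R^{-2}$, the lemma is proved.
\end{proof}

\section{Loss of stability on the remaining boxes}\label{s:sharp}

The second part of Theorem~\ref{t:sharp} is the long-wave instability of Meshalkin and Sinai~\cite{MS}. Without horizontal viscosity it occurs at every amplitude.

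\begin{proof}[Proof of Theorem~\ref{t:sharp}]
If $L_1=2\pi$, let $g=(0,\sin x_1,\cos x_1)$. If $L_2=2\pi$, let $g=(\cos x_2,0,\sin x_2)$. For every $b\in\R$, the field $U=Ah+bg$ satisfies $\nabla\times U=U$, and hence $U\cdot\nabla U=\frac12\nabla|U|^2$. It also satisfies $\pa_z^2U+Ah=0$. Thus $U$ is a mean-free steady solution, and it tends to $Ah$ as $b\to0$.

Now let $\max(L_1,L_2)>2\pi$, and choose a horizontal wave vector with $0<|k|<1$. The numbers $\beta_n=1-(|k|^2+n^2)^{-1}$ satisfy $\beta_0<0$ and $\beta_n>0$ for $n\ne0$. On this mode, the linearization of~\eqref{e:zeta} with $a=A$ reads
\[
\pa_t\zeta_n=(\mathcal L\zeta)_n:=-n^2\zeta_n-\tfrac12A|k|\,(\beta_{n-1}\zeta_{n-1}-\beta_{n+1}\zeta_{n+1}).
\]
The operator $\mathcal L$ is a bounded perturbation of $-N^2$. It has compact resolvent and generates an analytic semigroup on $\ell^2(\Z)$. Consequently, either all solutions decay exponentially, or $\mathcal L$ has an eigenvalue $\lambda$ with $\Re\lambda\ge0$.

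Along solutions, the form $Q=\sum_n\beta_n|\zeta_n|^2$ satisfies
\begin{equation}\label{e:Q}
\ddt Q=-2\sum_nn^2\beta_n|\zeta_n|^2\le0 .
\end{equation}
For the datum $\zeta_n(0)=\mathbf 1_{\{n=0\}}$, this gives $\beta_0|\zeta_0(t)|^2\le Q(t)\le\beta_0$. Thus $|\zeta_0(t)|\ge1$ for all $t$, and such an eigenvalue $\lambda$ exists.

Suppose that $\Re\lambda=0$. Then $Q$ is constant along the eigenmode, and~\eqref{e:Q} forces $\zeta_n=0$ for all $n\ne0$. The equation for $n=1$ then gives $\zeta_0=0$, which is impossible. Therefore $\Re\lambda>0$.

Finally, set $q=0$, that is, $\eta=-\zeta$. The divergence-free field determined by $(\zeta,\eta)$ is an eigenfunction of the linearization of~\eqref{e:NS} at $Ah$, with eigenvalue $\lambda$.
\end{proof}

\end{document}
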